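\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\pslc}{\mathrm{PSL}(2,\C)}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hull}{Hull}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The largest domain of discontinuity]{Primitive stable characters form the largest domain of discontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 3$, we show that an invariant open subset of the $\pslc$-character variety of the free group $F_n$ on which $\Out(F_n)$ acts properly discontinuously consists of primitive stable characters. This answers a question of Minsky.
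\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a free group of rank $n$, and let $\mathcal X(F)$ be the variety of characters of its representations into $\pslc$. The group $\Out(F)$ acts on $\mathcal X(F)$ preserving volume, and one would like to divide $\mathcal X(F)$ into a part where the action is properly discontinuous and a part where it is chaotic; see \cite{Lu, Ca}. The following is known.
\begin{enumerate}
\item The set $\mathcal{PS}(F)$ of \emph{primitive stable} characters is open and strictly contains Schottky space, and the action on it is properly discontinuous (Minsky \cite{Mi}).
\item For $n\ge3$, the action is minimal and ergodic on the open set of \emph{redundant} characters, those for which some proper free factor has dense image (Gelander--Minsky \cite{GM}).
\item A discrete faithful representation is primitive stable exactly when its parabolic curves and ending laminations are all disc-busting (Jeon, Kim, Ohshika and Lecuire \cite{JKO}).
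\end{enumerate}
In \cite{Mi}, Minsky asked whether $\mathcal{PS}(F)$ is a maximal domain of discontinuity, and whether the action on its complement is ergodic. We answer the first question.

\begin{thm}\label{main}
Let $n\ge3$. Every invariant open subset of $\mathcal X(F)$ on which $\Out(F)$ acts properly discontinuously is contained in $\mathcal{PS}(F)$.
\end{thm}

Let $\Omega$ be the interior of the set of characters which are Schottky on every proper free factor. By Sullivan's stability theorem \cite{Su}, this is the complement of the closure of the redundant characters. Theorem \ref{main} will follow from a more precise statement.

\begin{thm}\label{return}
Let $n\ge3$. If $\rho\in\Omega$ is not primitive stable, then there is a sequence of distinct elements of $\Out(F)$ which converges to the identity uniformly on a neighbourhood of $\rho$.
\end{thm}

We do not know whether such a $\rho$ exists, and we do not settle the question of ergodicity.

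In rank two, primitive stability is equivalent to a condition on traces studied by Bowditch \cite{Bo1} and Tan--Wong--Zhang \cite{TWZ}; see \cite{LX, Se}. That theory rests on the Farey tree, while the proof of (3) uses the quotient $3$-manifold. Neither is available here, since $\rho$ usually has dense image.

The idea of the proof is as follows. If $\rho$ is not primitive stable, we find infinitely many free splittings of $F$ which are geometrically short, and we show that they can be joined to one another through short splittings. This uses folding in the manner of Kapovich--Weidmann \cite{KW} and Souto \cite{So}, and an argument modelled on Whitehead's peak reduction. For each short splitting, we express the invariant volume form in terms of traces of short elements and twists about short geodesics. On $\Omega$ the traces have bounded derivatives. The twists are the main difficulty, and we control them by following a path back to a fixed splitting. As the volume form is always the same, none of its factors can degenerate, and this produces infinitely many bases of $F$ in which $\rho$ is bounded.

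\section{Preliminaries}
\subsection{Primitive stability and free splittings}
From now on $n\ge3$. An element of $F$ is \emph{primitive} if it belongs to a basis, and is a \emph{root} if it is not a proper power. An element or subgroup is \emph{separable} if it lies in a proper free factor. A representation is \emph{primitive stable} if an orbit map from the Cayley tree to $\HH$ sends the axes of all primitive elements to quasi-geodesics with uniform constants. \emph{Schottky} means faithful and convex cocompact; cyclic groups are allowed.

A \emph{free splitting} is a minimal action without inversions on a simplicial tree with trivial edge stabilisers. We call a free splitting of $F$ with one orbit of edges a \emph{sphere}. Adjacent vertex groups $A,B$ of a sphere satisfy either $F=A*B$, or $F=A*\gen c$ and $B=cAc^{-1}$. In the second case the sphere is \emph{non-separating}, and any $c$ with $F=A*\gen c$ is a \emph{stable letter}. Two $F$-trees are \emph{compatible} if they have a common refinement. This is equivalent to saying that the partitions defined by their edges are nested \cite{Gu}. Any two spheres are joined by a sequence of spheres in which consecutive terms are compatible \cite{Ha}. By Serre's lemma, there is a finite set $W\subset F$ such that in every sphere some element of $W$ is hyperbolic.

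\begin{lem}\label{separable}
Let $A,B$ be adjacent vertex groups of a sphere, and $\sigma$ a one-edge free splitting of $A$. Let $g\in A$ be elliptic in $\sigma$, and let $g'\in B$. If $B=cAc^{-1}$, assume that $c^{-1}g'c$ is also elliptic in $\sigma$. Then $\gen{g,g'}$ is separable.
\end{lem}
\begin{proof}
Let $A_1$ be a vertex group of $\sigma$ containing $g$. In the separating case, use $A_1*B$. Otherwise, after multiplying $c$ on the right by an element of $A$, either $c^{-1}g'c\in A_1$, or $c^{-1}g'c\in A_2$ with $A=A_1*A_2$. Use $A_1*\gen c$ or $A_1*cA_2c^{-1}$ respectively.
\end{proof}

\subsection{Tubes}
We lift representations to $\mathrm{SL}(2,\C)$, with Lie algebra $\g$, and write $h$ for $\rho(h)$. Let $h$ be a loxodromic root with complex length $\lambda_h$ and length $\ell_h=\operatorname{Re}\lambda_h$. Among the numbers $q\lambda_h-2\pi ip$ with $p,q\in\Z$ and $q\ge1$, let $\nu_h$ be one of least modulus, and write $q_h$ for its $q$. Put
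\[
\hat h=h^{q_h},\qquad X_h=\hat h-\hat h^{-1}\in\g,\qquad t_h=\frac{2\pi\ell_h}{|\nu_h|^2}\le\frac{2\pi}{|\nu_h|}.
\]
Take a coordinate in which $h$ is multiplication by $e^{\lambda_h}$. The \emph{position} of $\xi\in\C^*$ is the class of $\nu_h^{-1}\log\xi$ in the flat torus
\[
E_h=\C/\nu_h^{-1}(\Z\lambda_h+2\pi i\Z).
\]
This torus has area $t_h$ and is foliated by closed geodesics of length one. The position of a point of $\HH$ off the axis is that of the endpoint of the ray through it perpendicular to the axis.

Let $Y_h(D)$ be the set of points moved at most $D$ by some non-trivial power of $h$. It is a solid tube about the axis. By the usual formula for displacement, if some power of $h$ has bounded displacement at a point at distance $r$ from the axis, then $|\nu_h|e^r$ and the displacement of $\hat h$ are bounded. Also, points of $\partial Y_h(\epsilon)$ at distance at most $R$ have positions at distance at most $C(R)/\epsilon$. The Margulis lemma, applied to a power of $h$ and its conjugate by a power of $g$, gives the following.

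\begin{lem}\label{margulis}
For each $D$ there is $\epsilon>0$ such that $d(Y_g(D),Y_h(\epsilon))\ge1$ whenever $g,h$ are non-commuting elements of a Schottky group.
\end{lem}

Projections to convex sets will always be nearest point projections.

\begin{lem}\label{chain}
There is a constant $C$ with the following property. Let $Y_0,\dots,Y_m$ be closed convex sets with $d(Y_i,Y_{i+1})\ge1$. Then the projection of $Y_{i\pm1}$ to $Y_i$ has diameter at most $C$. If for $0<i<m$ these two projections are at least $R>C$ apart, then $d(Y_0,Y_m)\ge(m-1)(R-C)$, and the projections of $Y_1$ and $Y_m$ to $Y_0$ lie within $C$ of each other.
\end{lem}
\begin{proof}
Consecutive sets lie in half-spaces at distance at least $1$, which gives the first claim. Join the successive common perpendiculars by geodesics in the $Y_i$, and apply the local-to-global principle for quasi-geodesics.
\end{proof}

\subsection{Tight groups}
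For a Schottky group $A$, let $\Lambda_A$ be the limit set and $\Hull(A)$ its convex hull. Put $\delta_A(x)=\min_{a\neq1}d(x,ax)$, and let $H(A)$ be the closed convex hull of $\Hull(A)\cup\{\delta_A\le1\}$. It lies within a universal distance of this union, and
\begin{equation}\label{escape}
\delta_A(x)\ge 2d(x,H(A))-C
\end{equation}
for a universal $C$. We say that $A$ is \emph{$D$-tight} if $\delta_A\le D$ on $H(A)$.

We use the theorem of Bowditch \cite{Bo2} that the radius of an embedded ball contained in the convex core of $\HH/A$ is bounded in terms of the rank of $A$.

\begin{lem}\label{tight}
Let $A$ be a Schottky group of rank at most $n$.
\begin{enumerate}
\item If $\delta_A\le D$ on a non-empty connected invariant set $Y$, then $A$ is $D'$-tight, where $D'$ depends only on $D$ and $n$.
\item If $A$ is $D$-tight and not cyclic, every point of $\Hull(A)$ is within a distance depending only on $D$ of the centre of an ideal triangle with vertices in $\Lambda_A$.
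\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $A$ is not cyclic and, by projecting, that $Y\subset\Hull(A)$. Suppose that $x\in\Hull(A)$ and $\delta_A(x)>2R+D$ with $R$ large. The boundary of the convex core has area at most $4\pi n$. So for some $r\in[R/2,R]$, the sphere of radius $r$ about $x$ meets $\partial\Hull(A)$ in length at most $8\pi n/R$. Cover this intersection by finitely many disjoint discs of small total diameter. The rest of the sphere lies either inside or outside $\Hull(A)$. In the first case $\Hull(A)$ contains a large ball about $x$, contrary to Bowditch's theorem. In the second case the radial projection of $Y$ to the sphere lies in one disc. Then $\Lambda_A$ has small visual diameter from $x$, which is also absurd.

(2) Otherwise there is a sequence of examples whose limit sets, seen from the given point, converge to two points. Some even power of an element of least displacement moves the given point by an amount in $[1,2D+1]$, and it subconverges to a loxodromic element fixing these two points. Then $\Lambda_A$ misses a fundamental annulus for this power, so $A$ is cyclic.
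\end{proof}

We call a Schottky group \emph{$L$-built} if it is cyclic with generator of length at most $L$, or, recursively, if it has a one-edge free splitting whose adjacent vertex groups $A,B$ are non-trivial and $L$-built and satisfy $d(H(A),H(B))\le L$. The groups appearing in the recursion are its \emph{stages}. By Lemma \ref{tight} and induction, an $L$-built group of rank at most $n$ is $D$-tight with $D=D(L,n)$.

\subsection{Holomorphic families}
For the rest of the paper we fix $\rho\in\Omega$. It is irreducible, so the $\mathrm{SL}(2,\C)$-character variety is smooth at $\rho$, with tangent space $H^1(F,\g)$. Fix a Hermitian norm on this space. Fix also a small ball $U$ about $\rho$, relatively compact in a larger ball lying over $\Omega$, and represent the points of the larger ball by a holomorphic family of representations. The integers $p,q$ defining $\nu_h$ are always chosen at $\rho$.

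If $h$ is separable, each function $q\lambda_h-2\pi ip$ with $q\ge1$ takes values in the right half-plane. By the Schwarz lemma, its modulus and its real part vary on $U$ by a bounded factor, and
\begin{equation}\label{harnack}
\theta_h:=d\lambda_h/\ell_h\quad\text{satisfies}\quad\|\theta_h\|\le C,
\end{equation}
with constants independent of $h$. We refer to these facts as Harnack's inequality. We also use the fact that a holomorphic motion over a disc extends to a holomorphic motion of the whole sphere by quasiconformal maps \cite{Sl}, equivariantly if it was equivariant \cite{EKK}.

\begin{lem}\label{disjoint}
If $A,B$ are adjacent vertex groups of a sphere, then $\Lambda_A\cap\Lambda_B=\emptyset$ at every point of $\Omega$.
\end{lem}
\begin{proof}
Choose primitive elements $a$ of $A$ and $b$ of $B$, with $b=cac^{-1}$ in the non-separating case. An $A$-conjugate of $a$ and a $B$-conjugate of $b$ lie in a common free factor of rank two, so their fixed points are distinct throughout $\Omega$. These fixed points are dense in the limit sets, which move holomorphically. By Hurwitz's theorem, a point of $\Lambda_A$ and a point of $\Lambda_B$ which coincide for one representation coincide for all nearby ones. This is impossible, because we can conjugate $B$ arbitrarily while keeping $A$ fixed.
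\end{proof}

\section{Short splittings}
In this section, constants may depend on $\rho$.

\subsection{Carriers}
A \emph{carrier} $G$ is a free splitting of $F$ with at most $10n$ orbits of edges, together with an equivariant choice of convex sets $H_v\subset\HH$ for its vertices. If $v$ has trivial stabiliser, we call it trivial, and $H_v$ is a point. Otherwise its stabiliser $A_v$ must be $L$-built, and $H_v=H(A_v)$. The constant $L$ is fixed in the next lemma. Each edge is represented by a shortest segment between the sets at its ends, and $|G|$ is the sum of the lengths over the orbits of edges.

A \emph{marking} $\cP$ is a free splitting with one or two orbits of edges, possibly a subdivided sphere, with a point of $\HH$ assigned equivariantly to each edge. We write $p$ for a marking with one orbit, and $(p,q)$ for a marking which collapses to $p$ and to $q$. A carrier \emph{realises} $\cP$ if it has one or two orbits of trivial vertices of valence two, called \emph{marked}, such that $\cP$ is the tree dual to these vertices, with their points. Cutting at the marked vertices divides the tree into \emph{pieces}, whose stabilisers are separable. Let $|\cP|$ be the infimum of $|G|$ over the carriers realising $\cP$.

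\begin{lem}\label{normal}
There are $L,C,R_0$ such that every marking is realised by a carrier, called a normal form, which has no unmarked trivial vertex of valence two and satisfies:
\begin{itemize}
\item[$(*)$] if a vertex $v$ and an edge $e$ lie in the same piece, then $H_v$ projects to the segment $e$ within $C$ of the end which faces $v$ in the tree.
\end{itemize}
Moreover, $(*)$ still holds after we unmark any orbits of vertices at which the two edges are longer than $R_0$ and meet at an angle of at least $\pi/2$.
\end{lem}
\begin{proof}
Choose $1\ll L_1\ll\dots\ll L_{10n+2}=R_0\ll L\ll K$. Put
\[
c(G)=2n-\sum(2\operatorname{rank}A_v-1),
\]
summing over the orbits of non-trivial vertices. Take $G$ minimising $|G|+Kc(G)$ up to an error less than $1$. Erasing unmarked trivial vertices of valence at most two does not increase length, and we do this to $G$ and after each move below. Choose $j$ such that each edge is either \emph{short}, of length at most $L_j$, or \emph{long}, of length at least $L_{j+1}$. A \emph{cluster} is a maximal subtree of a piece with no long edge.

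Suppose that the quotient of a cluster contains a cycle or two non-trivial vertices. Collapse a suitable path of short edges through trivial vertices which either closes up or joins two non-trivial vertices. The new vertex group is $L$-built, and $c(G)$ decreases. By \eqref{escape} the length grows by less than $K-1$, a contradiction. Hence each cluster lies within $10nL_j$ of the set $H_v$ of one of its vertices, and has the same stabiliser as $v$. We take $v$ unmarked when possible.

Now consider the long edges leaving a cluster. The bounds in this paragraph depend only on $L_j$ and $n$. The first third of such an edge moves away from $H_v$ at unit speed up to a bounded error, since otherwise attaching the edge directly to $v$ would shorten $G$ by more than $1$. Two such edges travel together only for a bounded distance. If they differ by an element of $A_v$, this follows from \eqref{escape}. If not, we could shorten $G$ by folding their initial segments together.

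Thus a reduced path in a piece, with its passages through clusters replaced by geodesics, is locally a quasi-geodesic on the scale $L_{j+1}$, with constants depending only on $L_j$. It is therefore a quasi-geodesic, and $(*)$ follows. The same holds for paths through marked vertices of the kind described.
\end{proof}

Let $G$ realise $\cP$ and satisfy $(*)$. The \emph{slab} $\Sigma_e$ of an edge $e$ is the set of points whose projection to $e$ is more than $C'$ from both ends. If $C'$ is large, $(*)$ shows that the slabs of distinct edges of a piece are disjoint. Hence, if $A$ is the stabiliser of the piece, $\delta_A$ is large far inside a slab. After increasing $C'$, the slabs miss $H(A')$ for every $L$-built $A'<A$.

Let $G'$ be another carrier realising $\cP$. There are marked vertices of the piece on both sides of $\Sigma_e$, so the edges of the corresponding piece of $G'$ must cross $\Sigma_e$. Thus $|G'|$ is at least the sum of the widths of the slabs, and
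\begin{equation}\label{optimal}
|G|\le|\cP|+C_0
\end{equation}
for a constant $C_0$. Moreover, if $|G'|\le|\cP|+c$, then all but $c+C_0$ of the length of $G'$ is accounted for by one crossing of each slab.

Call a vertex of valence two \emph{$R$-deep} if its edges are longer than $R$ and meet at an angle of at least $3\pi/4$.

\begin{lem}\label{deep}
For each $c$ there is $R$ such that the following hold whenever $G'$ realises $\cP$ and $|G'|\le|\cP|+c$.
\begin{enumerate}
\item Some marked vertex of $G'$ is not $R$-deep.
\item If $\cP=(p,q)$ and the vertices for $q$ are $R$-deep, then $|p|\ge|\cP|-C_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be a normal form for $\cP$, and let $v$ be an $R$-deep marked vertex of $G'$. In one of the two pieces at $v$, let $\gamma$ and $e$ be the edges of $G'$ and $G$ at $v$. Any other edge $e'$ of this piece of $G$ has marked vertices different from $v$ on both sides. So $\Sigma_{e'}$ is crossed without using $\gamma$, and $\gamma\cap\Sigma_{e'}$ has length at most $c+C_0$. In particular $\gamma$ crosses no $\Sigma_{e'}$ wider than $c+C_0$, and it meets at most two such slabs. The narrower slabs and the complement of the slabs contain a bounded part of the length of $G'$. Hence, up to an error depending only on $c$, the segment $\gamma$ lies in $\Sigma_e$ and projects onto a part of $e$ of the same length.

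For large $R$, it follows that $e$ is long and almost tangent to $\gamma$ at $v$. So $(*)$ survives the unmarking of $v$ in $G$. Now (2) is \eqref{optimal} for the marking $p$. If (1) failed, $(*)$ would hold on the whole tree. An element of $W$ whose axis crosses the orbit of $e$ would then have length at least the width of $\Sigma_e$, which is impossible for large $R$.
\end{proof}

\begin{lem}\label{common}
Given $c$ and $R$, suppose that $|p|$ is sufficiently large and that $G_1,G_2$ realise $p$ with $|G_i|\le|p|+c$. Then we can subdivide one orbit of edges in each $G_i$, far from all vertices, and move the new vertex by at most $1$, so that the new vertices are $R$-deep and define the same marking.
\end{lem}
\begin{proof}
A normal form for $p$ has a very wide slab $\Sigma_e$. It contains boundedly many vertices of the corresponding pieces of $G_1$ and $G_2$, so it has a very wide sub-slab containing none. Exactly one edge of each $G_i$ crosses the sub-slab, and this edge passes very close to the central point on $e$. Put the new vertices at this point. The two edges divide the marked vertices of the piece in the same way, so they define the same sphere.
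\end{proof}

\subsection{Connectivity and finiteness}
A \emph{path} is a sequence of markings $(p_0,p_1),\dots,(p_{m-1},p_m)$. Its \emph{height} is $\max|(p_i,p_{i+1})|$.

\begin{prop}\label{connected}
For each $K$ there is $K'$ such that any $p,p'$ with $|p|,|p'|\le K$ are joined by a path of height at most $K'$.
\end{prop}
\begin{proof}
Some path joins them. We show that if its height $M$ is large, then it can be lowered to $M-1$. Realise $(p_i,p_{i+1})$ by a carrier $G_i$ with $|G_i|\le M+1$ and no unmarked trivial vertex of valence two. Take $R$ from Lemma \ref{deep} for $c=6$.

Call $p_i$ \emph{high} if $|p_i|\ge M-1-C_0$. The two ends of the path are not high. Replace each high $p_i$ in turn by the marking which Lemma \ref{common} gives for $G_{i-1}$ and $G_i$. If neither $p_i$ nor $p_{i+1}$ is high and $|(p_i,p_{i+1})|>M-1$, insert between them the marking defined by the midpoint of a longest edge of $G_i$.

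Each altered step is now realised by a carrier of length at most $M+5$, in which either both marked orbits are $R$-deep, or one is $R$-deep and the other is not high. By Lemma \ref{deep}, such a step has length at most $M-1$.
\end{proof}

\begin{lem}\label{short}
For each $K$ there is $K'$ with the following properties.
\begin{enumerate}
\item If $|\cP|\le K$, each non-trivial vertex group $A$ of $\cP$ is $K'$-built, and $H(A)$ is within $K'$ of the points of the incident edges. At a trivial vertex, these points are within $K'$ of each other.
\item If adjacent vertex groups $A,B$ of $p$ are $K$-tight, and $H(A),H(B)$ are within $K$ of the point of their edge, then $|p|\le K'$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), collapse the edges inside the pieces of a short carrier one orbit at a time. By \eqref{escape} the remaining edges stay of bounded length. For (2), the centre of a wide slab of a normal form would lie near a geodesic joining two marked vertices of a piece, hence near $H(A)$ or $H(B)$. This contradicts tightness.
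\end{proof}

\begin{prop}\label{finite}
There is $K$ such that, if only finitely many spheres admit a marking with $|p|\le K$, then $\rho$ is primitive stable.
\end{prop}
\begin{proof}
Let $w$ be primitive, with axis $\gamma$ in $\HH$. Say that $p$ \emph{carries} $w$ if the points $x_i$ of the successive edges crossed by the axis of $w$ in the sphere lie within $1$ of $\gamma$, and their projections advance along $\gamma$ by at least $10$ at each step. We regard this as true if $w$ is elliptic in the sphere, so some $p$ carries $w$.

Suppose that $p$ carries $w$ and $|p|$ is large. Let $q$ be defined by the midpoint of a longest edge $e$ of a normal form. By \eqref{optimal} and Lemma \ref{deep}(1), $|q|\le|p|-1$. Between its passages near $x_i$ and $x_{i+1}$, the line $\gamma$ crosses the slabs of the intervening translates of $e$ in order, up to an error of $1$ at their ends. The same is true along all of $\gamma$ if $w$ preserves a piece. Hence $q$ carries $w$. By repetition, $w$ is carried by some $p$ with $|p|\le K$.

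Assume that there are finitely many such spheres. In each of them fix an edge $e_0$, with vertex groups $A,B$, and fix $o\in\HH$. By Lemmata \ref{short} and \ref{disjoint}, the point of $e_0$ is at bounded distance from $o$. So if the axis of $w$ crosses the edges $g_ie_0$, then $g_io$ is at bounded distance from $x_i$. Since $A$ and $B$ are Schottky, the geodesic from $g_i$ to $g_{i+1}$ in the Cayley tree maps to a uniform quasi-geodesic. The concatenation of these geodesics therefore maps to a uniform quasi-geodesic along $\gamma$. As the orbit map is Lipschitz, the concatenation is itself a uniform quasi-geodesic, and stays near the axis of $w$. This gives the required bound. If $w$ is elliptic, the bound follows directly from the fact that $A$ and $B$ are Schottky.
\end{proof}

\section{The volume form}
From now on we consider sequences of objects and suppress the index; $\rho$ remains fixed. The words bounded, tight and built, and the symbol $\lesssim$, refer to constants independent of the index. We pass to subsequences freely, so that each of the boundedly many quantities which we consider is either bounded or tends to infinity. An element is \emph{short at $x$} if it has bounded displacement at $x$.

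\subsection{Tube splittings}
Let $A$ be a non-cyclic free factor of $F$, possibly $F$ itself. The complex $\g\to Z^1(A,\g)\cong\g^{\operatorname{rank}A}$ and the form $\tr(X[Y,Z])$ on $\g$ define a volume form $\omega_A$ on $H^1(A,\g)$. Up to sign it does not depend on the basis. For $A=\gen h$ we make the same definition, using $X_h$ as a basis of $H^0(A,\g)$. Since $1-\operatorname{Ad}h$ has eigenvalues $0$ and $1-e^{\pm\lambda_h}$, we get, up to a constant,
\begin{equation}\label{cyclic}
\omega_{\gen h}=\frac{\ell_h\sinh^2(\lambda_h/2)}{\sinh(\nu_h/2)}\,\theta_h .
\end{equation}
The coefficient is bounded if $\ell_h$ is, and the right side is $\pm d\tr h$ if $q_h=1$. The norm of a form on $H^1(A,\g)$ means the norm of its pull-back to $H^1(F,\g)$.

A \emph{tube splitting} $T$ of $A$ is a minimal $A$-tree with boundedly many orbits of edges, in which each edge joins a \emph{tube} to a \emph{page}. A page has non-abelian stabiliser. A tube has valence at least two, and its stabiliser is generated by a separable root $h$ of bounded length, which fixes every incident edge. Distinct tubes have distinct stabilisers, and we call the tube $h$. We allow $T$ to be a single page.

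Given an invariant family of numbers $\tau_e$, summing the terms $\pm\tau_eX_h$ along paths in $T$ gives a cocycle, called a \emph{twist}. Its class is trivial on each page and depends only on the differences $\tau_e-\tau_{e'}$ at the tubes. Let $\tau(T)$ be the exterior product of the unit twists along all edges but one at each orbit of tubes, and put
\[
\Theta_A=\iota_{\tau(T)}\,\omega_A .
\]
For cyclic $A$ put $\Theta_A=\omega_A$.

A \emph{twist coordinate at $h$} is a covector $\varphi$ whose value on every twist is $\tau_e-\tau_{e'}$, for two given edges $e\ne e'$ at $h$. Let $T'$ be obtained by folding $e$ and $e'$ together equivariantly, and deleting the tube if its valence becomes one. It is a tube splitting, compatible with every sphere compatible with $T$, and
\begin{equation}\label{fold}
\tau(T')=\pm\iota_\varphi\tau(T),\qquad \iota_{\tau(T')}\omega_A=\pm\varphi\wedge\iota_{\tau(T)}\omega_A .
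\end{equation}

Suppose now that a free factor $C$ has a one-edge free splitting with non-trivial adjacent vertex groups $A,B$, each of which is cyclic or has a tube splitting. Let $h\in A$ and $h'\in B$ be roots of bounded length, elliptic in these splittings. We form a tube splitting of $C$ as follows. If $h$ is not yet a tube, we add it as one, joined to the page which it fixes (to nothing if $A$ is cyclic), and likewise for $h'$. We join both tubes to a new page $\gen{h,h'}$, and delete tubes of valence one. The result is compatible with the given free splitting.

\begin{lem}\label{merge}
Put $z=\tr(X_hX_{h'})$. Up to a universal non-zero constant,
\[
\Theta_C=\Theta_A\wedge\Theta_B\wedge dz,
\]
where $\Theta_B$ is omitted if the free splitting is non-separating.
\end{lem}
\begin{proof}
Volume forms are multiplicative in the Mayer--Vietoris sequence
\[
0\to H^0(A)\oplus H^0(B)\to\g\xrightarrow{\ b\ }H^1(C)\to H^1(A)\oplus H^1(B)\to0,
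\]
in which the terms for $B$ are omitted in the non-separating case. The twists along the two edges of the new page are $\pm b(X_h)$ and $\pm b(X_{h'})$. The relations between them come from the $H^0$ terms, which we normalised by the same vectors. Finally $dz(b(Y))=\pm\tr(X_h[Y,X_{h'}])$ is the contraction of the volume form of $\g$ with $X_h$ and $X_{h'}$, and $dz$ vanishes on all twists.
\end{proof}

\subsection{Proper free factors}
Let $A$ be a proper free factor. Call a covector \emph{admissible} if it is $\omega_{\gen g}$ for a root $g\in A$ of bounded length, or if it is a bounded combination of boundedly many covectors $d\tr g$, where $g\in A$ is short at a point at which two non-commuting elements of $A$ are short. By \eqref{harnack}, admissible covectors have bounded norm.

\begin{prop}\label{stages}
Let $A$ be a built proper free factor. Its non-cyclic stages have tube splittings such that, for every stage $C$:
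\begin{enumerate}
\item the pages are tight, each tube $h$ has $t_h\to\infty$, and every element of bounded length is elliptic;
\item $\Theta_C$ is a bounded multiple of a product of admissible covectors;
\item $\|\Theta_A\|\lesssim\|\Theta_C\|$.
\end{enumerate}
\end{prop}
\begin{proof}
We argue by induction. By tightness, the two vertex groups from which $C$ is built contain roots $h,h'$ such that $\hat h,\hat h'$ are short at a common point. Apply Lemma \ref{merge}. The new page is tight by Lemma \ref{tight}, and $dz$ is admissible.

Suppose that two pages $P,P'$ at some tube $h$ have limit points $\xi,\xi'$ whose positions in $E_h$ are at bounded distance. The perpendicular ray from the axis of $h$ to $\xi$ lies in $\Hull(P)$. At the point $x$ where it leaves $Y_h(D)$, for a large fixed $D$, tightness gives a short element $g\in P\setminus\gen h$. In the same way, after conjugating by a power of $h$, we get $g'\in P'\setminus\gen h$ which is short at $x$.

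Seen from $x$, the elements $\hat h,g,g'$ converge, and the limits of $\gen{\hat h,g}$ and $\gen{\hat h,g'}$ are discrete and free \cite{Jo}. The limit of the function $s\mapsto\tr(ge^{sX_h}g'e^{-sX_h})$ is thus a polynomial of degree two if $\hat h$ becomes parabolic, and has the form $ae^{\mu s}+b+a'e^{-\mu s}$ with $aa'\ne0$ otherwise. In either case, for some fixed $j$, the covector $d\tr(g\hat h^jg'\hat h^{-j})$ takes a value bounded away from zero on the unit twist between $P$ and $P'$. So there is an admissible twist coordinate at $h$. We fold the two edges and apply \eqref{fold}. The new page is tight by Lemma \ref{tight}, since the hulls of the old pages in it have connected union.

After boundedly many folds, no such $P,P'$ remain. Then $t_h\to\infty$ for each tube. If an element is hyperbolic, apply Lemmata \ref{margulis} and \ref{chain} to the sets $Y_h(\epsilon)$ of the tubes along its axis. This shows that its length tends to infinity. Statements (2) and (3) are clear from the construction.
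\end{proof}

\subsection{Two estimates for short geodesics}
We say that $A$ \emph{surrounds} $h\in A$ if every point of $E_h$ is at bounded distance from the position of a point of $\Lambda_A$. The first estimate is in the spirit of McMullen's \cite{Mc1}, and uses the model deformation of a tube from Hodgson--Kerckhoff \cite{HK}. We also need the following consequence of the Matsushima--Murakami formula (see \cite{MP}): on a complete hyperbolic $3$-manifold, the Laplacian on $2$-forms with values in the flat $\g$-bundle is bounded below by a universal positive constant. Hence each closed compactly supported $2$-form $\kappa$ equals $d\beta$ with $\|\beta\|_{L^2}\lesssim\|\kappa\|_{L^2}$.

\begin{lem}\label{gain}
Let $A$ be a non-cyclic built proper free factor. Let $\mathcal H$ be a bounded number of roots of bounded length generating non-conjugate subgroups of $A$. Suppose that each $h\in\mathcal H$ has $q_h=1$ and is not surrounded by $A$. Then
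\[
\|\Theta_A\|\lesssim\prod_{h\in\mathcal H}t_h^{-3/2}.
\]
\end{lem}
\begin{proof}
Put $M=\HH/A$. For a root $g$, normalised to fix $0$ and $\infty$, consider the $\g$-valued form $\zeta^{-2}(w-\zeta)^2\partial_w\,d\zeta$ on $\C^*$. Let $\eta_g$ be its pull-back along the rays perpendicular to the axis. It is closed and $g$-invariant, and its norm at distance $r\ge1$ from the axis is comparable to $e^{-2r}$. Its component along $w\partial_w$ is $-2\,d\zeta/\zeta$, and the other components are exact.

Fix a small $\epsilon$. If $Y_g(\epsilon)$ has radius at least $3$, let $\chi_g$ be a radial function which falls from $1$ to $0$ across its outermost unit shell, and put $\kappa_g=d\chi_g\wedge\eta_g$. The shell has volume comparable to $t_g\gtrsim1$ in $M$, so
\[
\|\kappa_g\|_{L^2}\lesssim|\nu_g|^2t_g^{1/2}\lesssim\ell_g .
\]
By the period relation on a torus about the geodesic, pairing with $\kappa_g$ gives a fixed non-zero multiple of $d\lambda_g$. Thus, for a $1$-form $\beta$ which is closed on the tube,
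\begin{equation}\label{energy}
|\theta_g(\beta)|\lesssim\|\beta\|_{L^2}.
\end{equation}
For any other root of bounded length we have $\ell_g\gtrsim1$, and \eqref{energy} holds for $\beta$ closed near the geodesic, by averaging over nearby loops.

Let $h\in\mathcal H$. Some closed geodesic of length one in $E_h$ is at a distance tending to infinity from the positions of $\Lambda_A$; in particular $t_h\to\infty$. As $q_h=1$, the rays with these positions form a properly immersed annulus $Z$ in $M$, bounded by the geodesic of $h$. It meets the convex core only far inside $Y_h(\epsilon)$. Solve $d\beta=\kappa_h$ with $\|\beta\|_{L^2}\lesssim|\nu_h|^2t_h^{1/2}$. For a suitable constant $c$, the current
\[
u=\nu_h^{-2}\bigl(\chi_h\eta_h-\beta-c\,[Z]\otimes w\partial_w\bigr)
\]
is closed on $M$, and so defines a class in $H^1(A,\g)$.

If $g$ has bounded length and is not conjugate into $\gen h$, only $\beta$ contributes to $d\lambda_g(u)$, by Lemma \ref{margulis}. Hence $|\theta_g(u)|\lesssim t_h^{1/2}$. For $h$ itself, integrate along a loop parallel to $Z$ on which $\chi_h=1$. The form $\eta_h$ contributes $-2\nu_h$, and $\beta$ contributes $o(\ell_h)$, by \eqref{energy} for a smaller tube. So $|d\lambda_h(u)|$ is comparable to $|\nu_h|^{-1}$, and
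\[
|\theta_h(u)|\gtrsim(|\nu_h|\ell_h)^{-1}\gtrsim t_h^2 .
\]
If $h^j$ is short at a point where two non-commuting elements are short, then $j$ is bounded, because $t_h\to\infty$. In that case $d\tr h^j(u)$ is bounded. Therefore $|\alpha(u)|\lesssim t_h^{1/2}$ for every admissible $\alpha$.

We may assume that $\Theta_A\ne0$. Write $\Theta_A=J\alpha_1\wedge\dots\wedge\alpha_m$ as in Proposition \ref{stages}. Since $h$ is elliptic, $\theta_h$ vanishes on twists, so $\theta_h=\sum c_i\alpha_i$. Evaluating on $u$ gives $|c_i|\gtrsim t_h^{3/2}$ for some $i$. Replace $\alpha_i$ by $\theta_h$ and $J$ by $J/c_i$. We can repeat this for each element of $\mathcal H$, since the bound $t_h^{1/2}$ also applies to the covectors already inserted. Now use \eqref{harnack}.
\end{proof}

\begin{lem}\label{rigid}
If a tight proper free factor $A$ surrounds $h$, and $t_h\to\infty$, then $\|\theta_h\|\to0$.
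\end{lem}
\begin{proof}
On $A$, a unit tangent vector $u$ is induced by an invariant Beltrami differential $\mu$ of bounded norm, and $|\theta_h(u)|$ is twice the modulus of the mean of $\mu$ over $E_h$. For $y\in E_h$, let $x_y\in\partial Y_h(\epsilon)$ have position $y$. By assumption $x_y$ is at bounded distance from $\Hull(A)$.

Fix $R$. If $x_y$ is not at depth $R$ in the hull, then a definite area of the boundary of the convex core lies within bounded distance of it, by Lemma \ref{tight}(2). This boundary has bounded area and the tube is embedded in $\HH/A$. So the set of such $y$ has area bounded in terms of $R$.

If the depth of $x_y$ tends to infinity, any geometric limit based at $x_y$ has injectivity radius bounded above everywhere. Such a group has no non-zero invariant Beltrami differential \cite[Theorem 2.9]{Mc2}. Hence $\mu$, seen from $x_y$, tends weakly to zero, and so does its mean over the unit disc about $y$. Averaging over $y$ proves the lemma.
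\end{proof}

\subsection{The last page}
Call a sphere \emph{short} if it has a marking of bounded length. Call it \emph{reduced} if it is short, and is either separating or has no stable letter of bounded length. The next lemma is needed because $z$ is no longer a sum of traces of separable elements when $C=F$.

\begin{lem}\label{last}
Let $A,B$ be adjacent vertex groups of a reduced sphere. There are roots $h\in A$, $h'\in B$ of bounded length such that $z=\tr(X_hX_{h'})$ is bounded and
\[
\|dz\|\lesssim 1/s,\qquad\text{where } s=\max\bigl(1,(|z|+|\nu_h\nu_{h'}|)^{-1/2}\bigr).
\]
If $B$ is cyclic and its axis is at bounded distance from $H(A)$, then $|z|\lesssim|\nu_{h'}|$.
\end{lem}
\begin{proof}
We first claim that $d=d(H(A),H(B))$ is bounded throughout $U$. By \eqref{escape}, the common perpendicular diverges from its translates under $A$ and $B$. In the non-separating case, its two ends may also travel together after translation. If they do so for a distance of $d/2-R$, then some stable letter has length at most $2R+O(1)$. By hypothesis and Harnack's inequality, this forces $R\to\infty$. So if $d\to\infty$, every element hyperbolic in the sphere has length tending to infinity, contrary to the choice of $W$. In the separating case this argument does not use shortness.

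At $\rho$, take closest points $x_A\in\Hull(A)$ and $x_B\in\Hull(B)$. By tightness, choose $h,h'$ so that $\hat h$ is short at $x_A$ and $\hat h'$ at $x_B$. Now pass to any point of $U$. By Lemma \ref{disjoint}, $\Lambda_A\cup\Lambda_B$ moves by a uniformly quasiconformal map, which extends to a uniform quasi-isometry of $\HH$. Let $x_A',x_B'$ be the images of $x_A,x_B$. Then $\hat h$ is still short at $x_A'$, by Lemma \ref{tight}(2), or by Harnack's inequality if $A$ is cyclic. Likewise $\hat h'$ is short at $x_B'$.

Suppose that these points are far apart. Then $[x_A',x_B']$ is close to the common perpendicular of the hulls, and by the claim it contains a point $x$ near both $H(A)$ and $H(B)$. We show that $\hat h$ is short at any point $x$ of this segment near $H(A)$. This is clear if $x$ is near $x_A'$. Otherwise some $a\in A\setminus\{1\}$ is short at $x$, and has very small displacement at $x_A'$. By Lemma \ref{margulis} it is a power of $h$. Since $|\nu_h|$ stays minimal on $U$ up to a bounded factor, $\hat h$ is short at $x$. The same applies to $\hat h'$.

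In all cases $\hat h$ and $\hat h'$ are short at a common point, so $z$ is bounded on $U$. Put $z_0=8\sinh(\nu_h/2)\sinh(\nu_{h'}/2)$. As $h,h'$ never share a fixed point, $z-z_0$ has no zero on $U$. Cauchy's estimate for its square root, together with $\|dz_0\|\lesssim|\nu_h\nu_{h'}|$, bounds $dz$.

Under the last hypothesis, $x_B$ is near $H(A)$ by convexity. So $\hat h$ is short at $x_B$, where $X_{h'}$ has norm comparable to $|\nu_{h'}|$.
\end{proof}

\section{A lower bound for twists}
Let $S_0$ be a reduced sphere. Apply Proposition \ref{stages} to its vertex groups $A_0,B_0$, and then Lemma \ref{merge} to the roots given by Lemma \ref{last}. We get a tube splitting $T_0$ of $F$, compatible with $S_0$. We call its new page the \emph{last page}, and keep the notation $z,s$. The aim of this section is the following.

\begin{prop}\label{lower}
$\|\Theta_{A_0}\wedge\Theta_{B_0}\wedge dz\|\gtrsim1$, where $\Theta_{B_0}$ is omitted if $S_0$ is non-separating.
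\end{prop}

Below, $T$ is a tube splitting obtained from $T_0$ by folds.

\subsection{Twist coordinates}
\begin{lem}\label{coordinate}
Let $A,B$ be adjacent vertex groups of a sphere, and let $h\in A$ be a tube of $T$. Let $g\in A$ and $g'\in A\cup B$ lie outside $\gen h$ and fix different pages at $h$. If they have fixed points whose positions in $E_h$ are within $w$, then there is a twist coordinate at $h$ of norm $\lesssim1+w$.
\end{lem}
\begin{proof}
Let $\xi,\xi'$ be the fixed points. Conjugating $g$ by a power of $h$, we may assume that a branch of $f=\nu_h^{-1}\log(\xi/\xi')$ has modulus at most $w$ at $\rho$. Since $A$ is Schottky on $U$, and by Lemma \ref{disjoint}, $f$ is holomorphic on $U$ and takes no integer value. Schottky's theorem for $f/\lceil1+w\rceil$ gives $\|df\|\lesssim1+w$. On a twist, $df$ takes the value $\pm4\nu_h^{-1}\sinh(\nu_h/2)(\tau_e-\tau_{e'})$, and this coefficient is bounded away from zero.
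\end{proof}

Let $S$ be a sphere compatible with $T$. Their common refinement $\hat T$ is obtained by splitting one orbit of pages. Let $h$ be a tube and $A$ the vertex group of $S$ containing it. Call an edge at $h$ \emph{inner} if its page meets $A$ in a non-abelian group, and \emph{outer} otherwise. In $\hat T$, an outer edge ends at a vertex with group $\gen h$, which is adjacent to no other tube and so must be an end of an edge of $S$. There are therefore at most two outer edges at $h$. If there are two, they lead to conjugates of a page $\gen{h,chc^{-1}}$, where $c$ is a stable letter of $S$. There is at least one inner edge: otherwise $A=\gen h$, so that $S$ is separating and $h$ has valence one. In particular $A$ is not cyclic.

\begin{lem}\label{trivial}
In this situation there is a twist coordinate at $h$ of norm $\lesssim1+t_h$. If all tubes have $t\to\infty$ and $A$ surrounds $h$, then $T$ has a twist coordinate of bounded norm.
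\end{lem}
\begin{proof}
The page of an inner edge contains an element of $A\setminus\gen h$. The page of an outer edge contains a non-trivial element of a vertex group of $S$ adjacent to $A$. As $E_h$ has diameter at most $1+t_h$, Lemma \ref{coordinate} gives the first claim.

Suppose that the second claim fails. Then by Lemma \ref{coordinate}, Lemma \ref{chain} applies to the tubes between $h$ and any $A$-conjugate of $h$. The fixed points of these conjugates are dense in $\Lambda_A$. So every position in $E_h$ is near that of a fixed point of an element of $A$ in the page of an inner edge. If $h$ has an outer edge, Lemma \ref{coordinate} now applies with $w$ bounded. If not, there are two inner edges, and it applies because $E_h$ is connected.
\end{proof}

Let $Q$ be a free splitting of a free factor whose vertex groups are non-trivial and tight, and such that the sets $H$ of adjacent vertex groups are at bounded distance. We call such a $Q$ \emph{close}. For a large fixed $D$, define a graph $\cY(Q)$ as follows. Its vertices are the subgroups $\gen g$ generated by roots of length at most $D$ which are elliptic in $Q$. Two vertices in the same vertex group are joined if their sets $Y_g(D)$ meet. For each edge of $Q$ we also choose, equivariantly, one edge joining two such subgroups in the adjacent vertex groups whose sets $Y_g(D)$ meet. By tightness, $\cY(Q)$ is connected.

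\begin{lem}\label{wrap}
Let $\sigma$ be a close splitting of a proper free factor $A$. If a root $h\in A$ with $t_h\to\infty$ and $q_h\ge2$ is not elliptic in $\sigma$, then $A$ surrounds $h$.
\end{lem}
\begin{proof}
The union of the sets $Y_g(D)$ over the vertices of $\cY(\sigma)$ is connected and $h$-invariant. By Lemmata \ref{margulis} and \ref{chain}, it misses $Y_h(\epsilon)$, and the position of each of its points is near that of a limit point. A path in it from $x$ to $hx$ gives a loop in $E_h$ in the class of some $\lambda_h+2\pi ij$. Since $q_h\ge2$, this class is not a multiple of $\nu_h$. So the loop meets every leaf of the foliation by geodesics of length one.
\end{proof}

\subsection{Following a path}
\begin{lem}\label{step}
Suppose that each tube $h$ of $T$ has $t_h\to\infty$, and has $q_h\ge2$ or valence at least three. Let $S,S'$ be the spheres of a marking of bounded length, with $S$ compatible with $T$ and $S'$ not. Then either $T$ has a twist coordinate of bounded norm, or there is a tube $h$ of valence three with $q_h=1$, at which both edges of the last page end, and which has a twist coordinate of norm $\lesssim s$.
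\end{lem}
\begin{proof}
Assume that neither conclusion holds. We shall show that $S'$ is compatible with $T$.

\emph{Step 1. In a vertex group $A$ of $S$, each element of bounded length is elliptic in $T$, and two elements which are short at a common point fix a common page.}

The tubes along the axis, or between the two fixed subtrees, all lie in $A$. Consider their sets $Y_h(\epsilon)$, preceded and followed in the second case by the sets $Y_g(D)$ of the two elements. By Lemmata \ref{margulis} and \ref{coordinate}, Lemma \ref{chain} applies with $R\to\infty$. This gives a contradiction in both cases.

\emph{Step 2. Let $\sigma$ be a close splitting of $A$. A tube $h\in A$ is elliptic in $\sigma$ unless $q_h=1$, its valence is three, and it has two outer edges.}

Suppose that $h$ is not elliptic in $\sigma$. By Lemmata \ref{wrap} and \ref{trivial}, $q_h=1$. By Step 1, the fixed subtrees of the vertices of $\cY(\sigma)$ form a connected $A$-invariant subtree of $T$, and this misses $h$. An element of $A$ which fixes a vertex on the far side of $h$ must fix $h$. So all edges at $h$ but one are outer, which proves the claim.

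Call $h$ \emph{exceptional} if it is as in Step 2 and its page $P=\gen{h,chc^{-1}}$ is not separable. Then $S_0$ splits $P$, so $P$ contains a conjugate of the last page. Since $P$ has rank two and two orbits of edges, it is this conjugate. We have $s|\nu_h|\to0$, since otherwise $t_h\lesssim s$ and Lemma \ref{trivial} gives the second conclusion. Hence $|z|$ is comparable to $s^{-2}$. If the axes of $h$ and $chc^{-1}$ are at distance $d$, then $|z|\lesssim|\nu_h|^2e^d$. So for small $\epsilon$, the tube $Y_h(\epsilon/s)$ is non-empty and at distance at least $1$ from its image under $c$. In what follows we use $Y_h(\epsilon/s)$ in place of $Y_h(\epsilon)$ for an exceptional tube. By our assumption, Lemma \ref{coordinate} still forces the projections of its neighbours to be far apart.

\emph{Step 3. Suppose that the splitting $Q$ underlying the marking has no trivial vertex.}

By Lemma \ref{short}, $Q$ is close, and it induces a close splitting $\sigma$ of a vertex group $A$ of $S$. We claim that the ends $\gen g,\gen{g'}$ of each edge of $\cY(Q)$ fix a common page. By Step 1, we may assume that $g\in A$ and $g'\in B$, where $B$ is adjacent to $A$ in $S$. If the claim fails, list $g$, the tubes between the two fixed subtrees, and $g'$. An initial part of the list lies in $A$ and the rest in $B$. By Step 2 and Lemma \ref{separable}, the consecutive pair which passes from $A$ to $B$ either is separable or generates an exceptional page. So Lemmata \ref{coordinate} and \ref{chain} apply as before, contradicting $Y_g(D)\cap Y_{g'}(D)\ne\emptyset$.

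Thus $\cY(Q)$ maps equivariantly to $T$. A vertex which is a tube goes to that tube, any other vertex goes to its page, and edges pass through pages only. By minimality the map is onto, and the preimage of each tube is a single vertex. Likewise the midpoint of an edge of $S'$ has a single preimage under the natural map $\cY(Q)\to S'$. As $\cY(Q)$ is connected, the partitions of it defined by the edges of $T$ and of $S'$ are nested. Hence $S'$ is compatible with $T$.

\emph{Step 4. Suppose that $Q$ has a trivial vertex.}

Since $S\ne S'$ and $n\ge3$, we have $F=A*\gen c$, where one sphere is non-separating with vertex group $A$ and the other has vertex groups $A$ and $\gen c$. By Lemma \ref{short}, $c$ has bounded length. If $S$ is the separating sphere, then $\gen c$ contains no tube. It is thus a vertex group of $\hat T$, and splitting it shows that $S'$ is compatible with $T$.

Let $S$ be the non-separating sphere. If $c$ is elliptic in $T$, the edge of $S$ is a loop in $\hat T/F$ representing $c$, and again $S'$ is compatible with $T$. Otherwise, one period of the axis of $c$ in $\hat T$ contains one edge of $S$ and tubes $h_1,\dots,h_m\in A$. Apply Step 2 to the splitting by which $A$ is built. As before, $\gen{h_m,ch_1c^{-1}}$ is separable or is an exceptional page.

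If $m\ge2$, any three consecutive tubes lie in two adjacent vertex groups of $S$. Lemmata \ref{coordinate} and \ref{chain} then give $\ell_c\to\infty$, a contradiction. If $m=1$, put $X=X_{h_1}$. We have
\[
\tr(XcXc^{-1})=-\tr(Xc)^2-\det X\,\tr c^2 .
\]
Hence $|\tr(Xc)|\gtrsim1$ in the separable case, by Lemma \ref{margulis}, and $|\tr(Xc)|\gtrsim1/s$ in the exceptional case. But $d\tr c/\tr(Xc)$ is a twist coordinate at $h_1$, and $\|d\tr c\|$ is bounded. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Let $\mathcal H$ represent the orbits of tubes $h$ of $T_0$ which have $q_h=1$ and are not surrounded by their vertex group in $S_0$. These have $t_h\to\infty$. Starting with $T=T_0$, we fold until no tube is left. Each time we use the twist coordinate given by the first of the following rules which applies.
\begin{enumerate}
\item If some $t_h$ is bounded, or some tube is surrounded by its vertex group in $S_0$, Lemma \ref{trivial} gives one of bounded norm.
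\item If some tube has $q_h=1$ and valence two, Lemma \ref{trivial} gives one of norm $\lesssim t_h$. This removes the tube, which belongs to $\mathcal H$.
\item Otherwise, join $S_0$ to a fixed sphere $S_*$ by a path of bounded height, using Proposition \ref{connected}. The vertex groups of $S_*$ are fixed Schottky groups, whereas the tubes have length tending to zero. So $S_*$ is not compatible with $T$, and Lemma \ref{step} applies to some step of the path. Its second conclusion occurs at most once, and only if $\mathcal H\ne\emptyset$.
\end{enumerate}
The norm of $\Theta_F=\iota_{\tau(T_0)}\omega_F$ is a constant times that of $\tau(T_0)$. By \eqref{fold} and Lemmata \ref{merge}, \ref{gain} and \ref{last},
\[
\frac1s\prod_{h\in\mathcal H}t_h^{-1}\ \lesssim\ \|\Theta_F\|\ \lesssim\ \frac1s\prod_{h\in\mathcal H}t_h^{-3/2}.
\]
Therefore $\mathcal H$ is empty. All the twist coordinates used then had bounded norm, and $\|\Theta_F\|\gtrsim1$.
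\end{proof}

\section{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{return}]
By Proposition \ref{finite}, there is a sequence of distinct short spheres $S_0$. If $S_0$ is non-separating with vertex group $A$ and has a stable letter $c$ of bounded length, we replace it by the sphere with vertex groups $A$ and $\gen c$. This is short, by Lemma \ref{short} and the first paragraph of the proof of Lemma \ref{last}, and the spheres remain distinct. So we may assume that $S_0$ is reduced. By Propositions \ref{lower} and \ref{stages},
\begin{equation}\label{everystage}
\|\Theta_C\|\gtrsim1\quad\text{for every stage $C$ of a vertex group of $S_0$.}
\end{equation}
We claim that every stage has a basis in which its character converges to a Schottky character.

First let $C=\gen h$, and suppose that $\ell_h\to0$. Then $\nu_h\to0$. By \eqref{cyclic} and \eqref{everystage},
\[
\ell_h\gtrsim|\nu_h|,\qquad|\sinh(\lambda_h/2)|\gtrsim1,\qquad\|\theta_h\|\gtrsim1 .
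\]
Hence $t_h\to\infty$ and $q_h\ge2$. On a path of bounded height from $S_0$ to $S_*$, there is a step with spheres $S,S'$ such that $h$ is elliptic in $S$ and not in $S'$. If the splitting of this step has no trivial vertex, Lemmata \ref{wrap} and \ref{rigid} give $\|\theta_h\|\to0$, a contradiction. If it has a trivial vertex, then $S$ has vertex groups $A$ and $\gen h$, and by Lemma \ref{short}, $h$ is short at a point near $H(A)$. This point is near the axis of $h$, since $|\sinh(\lambda_h/2)|\gtrsim1$. Lemma \ref{last} for the reduced sphere $S$ now gives $\|dz\|\to0$, contrary to Proposition \ref{lower} for $S$. So $\ell_h\gtrsim1$, as claimed.

Next let $C$ be built from groups $A,B$ for which the claim holds. Then $H(A)/A$ and $H(B)/B$ have bounded diameter, so $C$ has a basis whose elements are short at a common point. Neither $A$ nor $B$ contains roots with $t_h\to\infty$. Hence the tube splitting of $C$ is a single page, and $\Theta_C=\omega_C$. Using the basis, restriction to $C$ gives a holomorphic map from $U$ to a fixed character variety. These maps are bounded, by Harnack's inequality, so they subconverge. The limit takes discrete faithful values \cite{Jo}, and by \eqref{everystage} it is a submersion at $\rho$. Its value at $\rho$ is thus interior to the set of discrete faithful characters, and is Schottky by \cite{Su}. This proves the claim.

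Applying the first part of this argument to $S_0$ itself, we get a basis of $F$, adapted to $S_0$, whose elements are short at a common point. Restore the index, and let $\phi_k\in\Out(F)$ be the change to this basis. A basis is adapted to only finitely many spheres, so we may take the $\phi_k$ distinct. The traces of products of at most three distinct basis elements are coordinates on the character variety, and these products are primitive. By Harnack's inequality, the maps $\phi_k|_U$ subconverge to a holomorphic map $\phi$.

The character $\phi(\rho)$ is irreducible, since it is Schottky on a non-cyclic free factor. Each $\phi_k$ preserves the volume form up to sign, so $\phi$ is biholomorphic near $\rho$. Therefore $\phi_l^{-1}\phi_k$ tends to the identity near $\rho$ as $k,l\to\infty$, and we can choose a sequence of distinct elements of this form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
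Let $\mathcal D$ be an invariant open set on which the action is properly discontinuous, and write $F=A*\gen c$. Suppose that a point of $\mathcal D$ is not Schottky on $A$. By Sullivan's theorem, as in \cite[Lemma 3.2]{Mi}, it can be perturbed to some $\rho'\in\mathcal D$ with $\rho'(A)$ dense. Choose distinct $a_j\in A$ with $\rho'(a_j)\to1$. The automorphisms fixing $A$ and sending $c$ to $ca_j$ are distinct in $\Out(F)$, and the images of $\rho'$ under them converge to $\rho'$. This is impossible. Hence $\mathcal D\subset\Omega$, and Theorem \ref{return} shows that $\mathcal D\subset\mathcal{PS}(F)$.
\end{proof}

\end{document}
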